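\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\bs}{\mathrm{bs}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\poly}{\mathrm{poly}}

\title{A near-optimal algorithm for properly learning\\
shallow decision trees under any distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a membership query algorithm that properly learns depth-$d$ decision
trees over $n$ features, to error $\eps$ under an arbitrary unknown
distribution, in time
\[ (d/\eps)^{O(d)}\cdot \tilde O(n). \]
Its hypothesis is no deeper and no larger than the target, and the features may
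be Boolean or real. For constant $\eps$, this lowers the dependence on depth
from $2^{O(d^2)}$ to $2^{O(d\log d)}$, against a lower bound of
$2^{\Omega(d)}$. In particular, trees of logarithmic depth are properly
learnable in time $n^{O(\log\log n)}$. This was known for the uniform
distribution, but the distribution-free bound had been $n^{O(\log n)}$ since
Ehrenfeucht and Haussler (1989). We also learn size-$s$ trees of any depth,
using larger trees as hypotheses, in time
$(K\log s/\eps)^{O(\log s)}\cdot\tilde O(n)$, where $K$ is the average block
sensitivity of the target under the distribution.
\end{abstract}

\section{Introduction}

Decision trees are valued because a person can read them. A tree of small depth
is especially easy to read, since each of its predictions is justified by a few
tests. A basic task in learning theory and in explainable ML is therefore to
turn a black box model into a shallow tree that agrees with it on the data. The
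features of real data are correlated in unknown ways, so we would like to assume
nothing about their distribution.

\begin{definition}[Distribution-free proper learning with queries]
A learner is given query access to a target $f:\zo^n\to\zo$, independent
examples drawn from an unknown distribution $\mu$, and $\eps\in(0,1/2]$. With
probability at least $0.99$, it must output a decision tree $T$ whose
{\sl error} $\Pr_{x\sim\mu}[T(x)\ne f(x)]$ is at most $\eps$.
\end{definition}

If the hypothesis need not be a tree, then decision trees can be learned with
queries in polynomial time~\cite{KM93,Bsh93}. Proper learning has proved much
harder. Ehrenfeucht and Haussler~\cite{EH89} learn size-$s$ trees in time
$n^{O(\log s)}$. For depth-$d$ trees, the fastest algorithm we know of is due to
Bshouty and Haddad-Zaknoon~\cite{BH21} and takes time
$2^{O(d^2)}\cdot\poly(n,1/\eps)$. At logarithmic depth, both bounds are
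$n^{O(\log n)}$. Blanc, Lange, Qiao, and Tan~\cite{BLQT22} achieved
$n^{O(\log\log n)}$ for the uniform distribution. Whether $n^{O(\log n)}$ can be
beaten under all distributions was left open, even for trees of logarithmic
depth.

\subsection{Our contributions}

We show that for such trees it can, and we determine the exponent up to a factor
of $\log d$.

\begin{theorem}\label{thm:depth}
There is a learner that, given $d\ge1$, has the following guarantee under every
distribution. If $f:\zo^n\to\zo$ is computed by a decision tree of depth at most
$d$ and size $s$, then the learner runs in time
\[ (d/\eps)^{O(d)}\cdot\tilde O(n) \]
and its hypothesis has depth at most $d$ and size at most $s$. It uses
$2^{O(d)}\cdot\poly(1/\eps,\log n)$ examples and queries.
\end{theorem}

For constant $\eps$, this is time $n^{O(\log\log n)}$ at depth $O(\log n)$. It
is polynomial time up to depth $O(\log n/\log\log n)$, where the previous limit
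was $O(\sqrt{\log n})$.

Our second result allows any depth. The {\sl block sensitivity} $\bs(f,x)$ is
the largest number of disjoint sets of features such that flipping any one of
the sets changes $f(x)$. It is at most the length of the path that $x$ follows
in any tree for $f$.

\begin{theorem}\label{thm:size}
There is a learner that, given $s\ge2$ and $K\ge1$, has the following guarantee.
If $f:\zo^n\to\zo$ is computed by a decision tree of size at most $s$, and $\mu$
is any distribution with $\mathbb E_{x\sim\mu}[\bs(f,x)]\le K$, then the learner
runs in time
\[ \Big(\frac{K\log s}{\eps}\Big)^{O(\log s)}\cdot\tilde O(n) \]
and its hypothesis has size $(K\log s/\eps)^{O(\log s)}$.
\end{theorem}

Thus almost-polynomial time needs only that the target have polylogarithmic
depth {\sl on average} over the data. We note two special cases.
\begin{itemize}
\item[$\circ$] {\sl Targets of low sensitivity.} Suppose that no input has more
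than $S$ sensitive features, where $S\ge1$. Then $\bs(f,x)\le K:=2S^4$ for all
$x$~\cite{Hua19}, and $f$ has a tree of depth at most $K^3$~\cite{BBCMW01}, so
we may assume $\log s\le K^3$. The running time is
$(S/\eps)^{O(\log s)}\cdot\tilde O(n)$ under every distribution. In other words,
$S/\eps$ replaces the dimension in the bound of~\cite{EH89}.
\item[$\circ$] {\sl Smooth distributions.} Suppose that every subcube of
codimension $j$ has probability at most $2^{-\alpha j}$, where $0<\alpha\le1$.
The leaf reached by $x\sim\mu$ has entropy at most $\log s$, so its expected
depth is at most $(\log s)/\alpha$. All size-$s$ trees are then learned in time
$(\log s/(\alpha\eps))^{O(\log s)}\cdot\tilde O(n)$.
\end{itemize}

Next, we turn to numerical features. A {\sl threshold tree} is a decision tree
whose nodes make tests of the form $x_i\le\theta$. A feature may be tested many
times along a path.

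\begin{theorem}\label{thm:real}
Theorem~\ref{thm:depth} holds for threshold trees over $X^n$, for every
$X\subseteq\mathbb R$, with bounds that do not depend on $X$. Comparing or
copying feature values is charged unit cost.
\end{theorem}

\paragraph{Testing.} The distribution-free tester of~\cite{BH21} takes time
$2^{O(d)}\cdot\poly(n,1/\eps)$ to distinguish depth-$d$ trees from functions
that are far from all trees of depth $d^2$. We remove the gap between the two
depths, at the cost of a factor $\log(d/\eps)$ in the exponent.

\begin{corollary}\label{cor:test}
Given queries to any $f:\zo^n\to\zo$ and examples from any $\mu$, one can
distinguish the following cases with probability $2/3$ in time
$(d/\eps)^{O(d)}\cdot\tilde O(n)$: either $f$ has a decision tree of depth at
most $d$, or every such tree has error more than $\eps$.
\end{corollary}

\paragraph{Lower bounds and scope.} A standard argument shows that
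$\Omega(2^d)$ time is necessary. Let $f$ be a random function of the first $d$
features and let $\mu$ be uniform. A learner that sees at most $2^{d-1}$ values
of $f$ has expected error at least $1/4$, so it fails for $\eps=0.1$. The
complexity of properly learning depth-$d$ trees is therefore
$2^{\tilde\Theta(d)}$ whenever $1/\poly(d)\le\eps\le0.1$, up to factors
polynomial in $n$.

We do not determine whether the remaining $\log d$ factor is necessary. When
$\eps=2^{-\Omega(d)}$, Theorem~\ref{thm:depth} does not improve on~\cite{BH21},
and when $K=n^{\Omega(1)}$, Theorem~\ref{thm:size} does not improve
on~\cite{EH89}. Some growth of the hypothesis in Theorem~\ref{thm:size} is
needed. Returning a tree of size $O(s)$ is NP-hard for a small constant
$\eps$~\cite{KST24}, and one may always take $K=n$, so doing this within our
time bound would put NP in randomized quasipolynomial time.

\subsection{Overview of our algorithm and techniques}

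We build on the implicit decision tree method that Blanc, Koch, Lange, and
Tan~\cite{BKLT22a} used to find the nearest counterfactuals of a monotone model.
It has two parts. First, a small certificate names the few features worth
branching on, so that a huge tree can be explored on demand. Second, the
exploration is confined to paths that deviate at most $k$ times from a given
input. Together these replace the dimension by the sensitivity in a brute-force
bound of $n^{O(k)}$. We use both parts to do the same for proper learning.

The tree that~\cite{BKLT22a} explore cannot serve as our hypothesis, since its
depth is only within a polynomial of optimal. We instead use certificates to
explore the unknown {\sl target} tree $T^\star$. We draw a sample and compute a
small certificate $C(x)$ for each example $x$. Consider the feature $i$ at the
root of $T^\star$. If $i$ lies in many of the certificates, then it is one of a
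few such features, and we can try them all. If it lies in few of them, we throw
away the examples whose certificates contain it. On each remaining example, $f$
is unaffected by the value of $x_i$. So {\sl either} subtree of the root labels
all of these examples correctly, and we can move to a subtree without making a
query. This step can be repeated, because a certificate protects against
simultaneous changes to all the features outside it.

In the second case we do not know $i$, and there may be about $n$ possibilities.
We avoid identifying it. We pack the rare features into a few {\sl buckets},
each of which meets few certificates, and guess only the bucket that contains
$i$. The search then has $\poly(d/\eps)$ choices at each of $d$ levels.

For deep trees, we always skip to the {\sl smaller} subtree. This can happen
only $\log s$ times along a path, so a certificate need only rule out the leaves
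within $\log s$ deviations of its example. Such a certificate can be assembled
from sparse counterfactuals. Discarding a whole bucket has a second benefit
here: the surviving examples are labeled by the subtree with no mistakes at all.
This property passes to every subset of them, which is what the recursion
of~\cite{EH89} requires.

\subsection{Related work}

The closest work is~\cite{BLQT22}, from which we take the plan of pruning the
target until each query comes from a short list, and then searching over the
lists. Their lists consist of influential features, and their analysis uses the
uniform distribution. Their algorithm is also agnostic and returns a tree of
size $s$ at any depth, so our results do not subsume theirs. Later work treats
product distributions~\cite{SGBH26} and distributions that are themselves
shallow trees~\cite{BLMT23}. Boix-Adser\`a~\cite{Boi24} allows any distribution,
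but assumes access to a trained network whose internal representation encodes
the paths of the tree. In the distribution-free query model, \cite{BH21} first
find the relevant features and then search exhaustively, in time
$s^{O(d)}\cdot\poly(n,1/\eps)$.

On the hardness side, Koch, Strassle, and Tan show that learning with a
hypothesis of optimal or nearly optimal size is NP-hard, even with
queries~\cite{KST23b,KST24}. They suggest that the algorithm of~\cite{EH89} may
be optimal even for query learners~\cite{KST24}. By Theorem~\ref{thm:size}, for
$s=\poly(n)$ and constant $\eps$, this can hold only on targets whose average
block sensitivity is $n^{\Omega(1)}$. In~\cite{KST23a} they prove conditional
lower bounds for targets that agree with a shallow tree only on the support of
$\mu$, and ask which assumptions avoid such bounds. We assume that $f$ is a tree
everywhere, and we query it off the support. Some such access appears to be
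needed: see~\cite{Var26} for the hardness of learning from examples alone,
and~\cite{BDS20} for the weakness of queries very close to the examples.

Several of our ingredients are familiar. Building trees from certificates goes
back to Blum and Impagliazzo~\cite{BI87}, among others, and building
certificates from disjoint sensitive blocks goes back to Nisan~\cite{Nis91}.
The query complexity of finding certificates is studied in~\cite{BKLT22b}. We
find blocks by random separation~\cite{CCC06} and shrink them as in delta
debugging~\cite{ZH02}. Querying the features that are likely to be in a
certificate resembles the heavy-query method of black box
cryptography~\cite{BM09}.

\subsection{Preliminaries}

Logarithms are base $2$, we assume $n\ge2$, and $\tilde O(n)$ means
$n\cdot\poly(\log n)$. The {\sl size} of a tree is its number of leaves. For
$R\subseteq[n]$, let $x^{\oplus R}$ be $x$ with the features in $R$ flipped. We
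call $R$ a {\sl sensitive block} of $x$ if $f(x^{\oplus R})\ne f(x)$, that is,
if $x^{\oplus R}$ is a counterfactual for $x$.

\paragraph{Restrictions and paths.} A restriction $\rho$ assigns bits to a set
$\Dom(\rho)\subseteq[n]$ of size $|\rho|$. We write $\rho_{i\gets a}$ for its
extension by $i\mapsto a$. Until Section~\ref{sec:real}, we fix a tree $T^\star$
for $f$ that meets the promised bounds, with no feature repeated along a path.
It is used only in the analysis. For a node $v$ of $T^\star$, let $\pi_v$ be the
restriction along the path to $v$, let $\size(v)$ be the size of its subtree,
and let $v_0,v_1$ be its children. The {\sl deviations} of $x$ from this path
are
\[ \Delta(x,v)=\{i\in\Dom(\pi_v): x_i\ne\pi_v(i)\}. \]

\paragraph{Samples.} Repeated examples are treated as distinct elements of a
sample. A set of examples is {\sl pure} if $f$ is constant on it. The empty set
is pure, with label $0$.

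\begin{fact}\label{fact:occam}
Draw $m(\sigma)=\lceil(36/\eps)(2\sigma\ln(n+2)+6)\rceil$ examples. Except with
probability $1/400$, every tree of size at most $\sigma$ that misclassifies at
most an $\eps/2$ fraction of them has error at most $\eps$.
\end{fact}

\begin{proof}
Listing nodes in preorder shows that there are at most $(n+2)^{2\sigma}$ trees
of this size. By the Chernoff bound, a tree with error more than $\eps$
misclassifies at most an $\eps/2$ fraction of $m$ examples with probability at
most $e^{-\eps m/8}$. A union bound gives $e^{-6}<1/400$.
\end{proof}

\paragraph{Structure of the rest of this paper.} Section~\ref{sec:tools}
introduces our tools and states a lemma on finding certificates. Assuming that
lemma, Sections~\ref{sec:depth} and~\ref{sec:size} prove
Theorems~\ref{thm:depth} and~\ref{thm:size}. Section~\ref{sec:cert} proves the
lemma, and Section~\ref{sec:real} proves Theorem~\ref{thm:real}.

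\section{Navigating an unknown tree with certificates}\label{sec:tools}

A {\sl certificate} for $x$ is a set $C\subseteq[n]$ such that $f(y)=f(x)$
whenever $y$ agrees with $x$ on $C$. Equivalently, $C$ meets $\Delta(x,\lambda)$
for every leaf $\lambda$ whose label is not $f(x)$. In a deep tree some leaves
cannot be found with few queries, so we use a weaker notion.

\begin{definition}[Local certificate]\label{def:local}
A set $C\subseteq[n]$ is an {\sl $(H,r)$-certificate} for $x$ if it meets
$\Delta(x,\lambda)$ for every leaf $\lambda$ of $T^\star$ that has label
different from $f(x)$, depth at most $H$, and $|\Delta(x,\lambda)|\le r$.
\end{definition}

If $T^\star$ has depth at most $d$, then a $(d,d)$-certificate is a certificate.

\paragraph{Example.} Let $f$ be the majority of $x_1,x_2,x_3$, and suppose that
these three features are always equal under $\mu$. No single flip changes the
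label of any example, so influence under $\mu$ cannot tell them from the other
$n-3$ features. Yet every certificate of every example contains at least two of
them.

\paragraph{Our key technical lemma.} Small local certificates can be found with
a number of queries whose exponent is $r$ rather than $H$.

\begin{lemma}[Finding local certificates]\label{lem:cert}
Let $1\le r\le H$ and $b\ge1$ be integers, let $\gamma\in(0,1/2]$, and put
$Q=(e(1+H/r))^r$. There is a randomized procedure $\textsc{Cert}_f(x)$ that
makes $Q\cdot\poly(r,b,\log n,\log(1/\gamma))$ queries, spends $\tilde O(n)$
time per query, and has the following properties.
\begin{enumerate}
\item It returns either $\bot$ or a set of at most $(2r+1)b$ features. It
returns $\bot$ only if $\bs(f,x)>b$.
\item If $T^\star$ has fewer than $2^{r+1}$ leaves, then with probability at
least $1-\gamma$ the output is $\bot$ or an $(H,r)$-certificate for $x$.
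\end{enumerate}
The resource bounds and the first property hold for every function $f$.
\end{lemma}

\paragraph{Shortlists.} Suppose from now on that each example $x$ carries a set
$C(x)$ of at most $c$ features, and fix $\tau\in(0,1)$. For a set $Y$ of
examples, a feature $i$, and $B\subseteq[n]$, define
\begin{gather*}
w_Y(i)=|\{x\in Y:i\in C(x)\}|,\\
Y_{i=a}=\{x\in Y:x_i=a\},\qquad
Y_{-B}=\{x\in Y:C(x)\cap B=\varnothing\}.
\end{gather*}
The next operation tells our searches where to branch. It plays the part of the
{\sc Query} operation of~\cite{BKLT22a}, but offers several options in place of
one.

\begin{lemma}[Shortlists]\label{lem:list}
For $Y\ne\varnothing$ and $A\subseteq[n]$, there is a procedure
$\textsc{Shortlist}(Y,A)$ that runs in time $O(n+c|Y|)$ and partitions
$[n]\setminus A$ into at most $L:=c/\tau+1$ parts. Each part is either
\begin{itemize}
\item[$\circ$] a single {\sl heavy feature} $i$, with $w_Y(i)>\tau|Y|$, or
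\item[$\circ$] a {\sl bucket} $B$, with $|Y\setminus Y_{-B}|\le2\tau|Y|$.
\end{itemize}
\end{lemma}

\begin{proof}
Give each heavy feature its own part. Add the other features one at a time to a
bucket, and start a new bucket as soon as its total weight exceeds $\tau|Y|$.
Then each bucket $B$ satisfies
$|Y\setminus Y_{-B}|\le\sum_{i\in B}w_Y(i)\le2\tau|Y|$. Every part except
possibly the last bucket has weight more than $\tau|Y|$, and the total weight is
at most $c|Y|$.
\end{proof}

\paragraph{Anchors.} The state of a search is a restriction $\rho$ together with
a set $Y$ of examples that are all consistent with $\rho$. An anchor records
where this state sits in $T^\star$, and which features were skipped on the way.

\begin{definition}[Anchor]\label{def:anchor}
Let $v$ be a node of $T^\star$ and $Z\subseteq\Dom(\pi_v)$. We say that $(v,Z)$
{\sl anchors} the state $(Y,\rho)$ if
\begin{enumerate}
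\item every $i\in\Dom(\pi_v)\setminus Z$ lies in $\Dom(\rho)$ and has
$\rho(i)=\pi_v(i)$, and
\item $C(x)\cap Z=\varnothing$ for every $x\in Y$.
\end{enumerate}
\end{definition}

The root of $T^\star$, with $Z=\varnothing$, anchors every state. The first
condition implies that $v$ has depth at most $|\rho|+|Z|$.

\begin{lemma}[Moving an anchor]\label{lem:anchor}
Suppose that $(v,Z)$ anchors $(Y,\rho)$.
\begin{enumerate}
\item[(a)] For any $i\notin\Dom(\rho)$ and $a\in\zo$, it also anchors
$(Y_{i=a},\rho_{i\gets a})$.
\item[(b)] If $v$ queries $i\in\Dom(\rho)$, then $(v_{\rho(i)},Z)$ anchors
$(Y,\rho)$.
\item[(c)] If $v$ queries $i\in B$, then $(v_a,Z\cup\{i\})$ anchors
$(Y_{-B},\rho)$ for both $a\in\zo$.
\item[(d)] If $v$ is a leaf of depth at most $H$, $|Z|\le r$, and $C(x)$ is an
$(H,r)$-certificate for each $x\in Y$, then $Y$ is pure.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions of Definition~\ref{def:anchor} survive extending $\rho$ and
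shrinking $Y$, which gives (a). In (b), the one new step of the path agrees with
$\rho$. In (c), the one new feature of the path is added to $Z$, and no example
in $Y_{-B}$ has it in its certificate.

For (d), take $x\in Y$. Since $x$ is consistent with $\rho$, the first condition
gives $\Delta(x,v)\subseteq Z$. So $\Delta(x,v)$ has at most $r$ elements, and by
the second condition it misses $C(x)$. By Definition~\ref{def:local}, $f(x)$ is
the label of $v$.
\end{proof}

\section{Using shortlists to learn shallow trees: Proof of
Theorem~\ref{thm:depth}}\label{sec:depth}

\paragraph{Intuition.} The shortlist is a partition, so some part of it contains
the feature queried at the anchor. Whether that part is a heavy feature or a
bucket, choosing it moves the anchor one level down. After $d$ correct choices
the anchor is a leaf, and the remaining examples all have the same label.

\subsection{A helper algorithm that fits the sample}

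\begin{framed}
\noindent$\textsc{FitShallow}(Y,\rho,k)$:
\begin{enumerate}
\item If $Y$ is pure, return a leaf with its label. Otherwise, if $k=0$, fail.
\item Compute $\textsc{Shortlist}(Y,\Dom(\rho))$ and form the following
candidates, omitting any that involve a failed call.
\begin{enumerate}
\item For each bucket $B$: the tree $\textsc{FitShallow}(Y_{-B},\rho,k-1)$.
\item For each heavy feature $i$: the tree that queries $i$ and, on answer $a$,
continues with $\textsc{FitShallow}(Y_{i=a},\rho_{i\gets a},k-1)$.
\end{enumerate}
\item Return a candidate of minimum size, or fail if there is none.
\end{enumerate}
\end{framed}

\begin{lemma}[Accuracy of {\sc FitShallow}]\label{lem:shallow-sound}
Any tree returned by $\textsc{FitShallow}(Y,\rho,k)$ has depth at most $k$ and
misclassifies at most $2\tau k|Y|$ examples of $Y$.
\end{lemma}

\begin{proof}
We use induction on $k$. A leaf from Line~1 makes no mistakes. A candidate from
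Line~2a makes at most $2\tau(k-1)|Y|$ mistakes on $Y_{-B}$, and there are at most
$2\tau|Y|$ other examples. A candidate from Line~2b makes at most
$2\tau(k-1)(|Y_{i=0}|+|Y_{i=1}|)$ mistakes. Each level of the recursion adds at
most one to the depth.
\end{proof}

\begin{lemma}[Success of {\sc FitShallow}]\label{lem:shallow-complete}
Suppose that $T^\star$ has depth at most $d$ and each $C(x)$ is a
$(d,d)$-certificate. If $(v,Z)$ anchors $(Y,\rho)$ and the subtree at $v$ has
height at most $k$, then $\textsc{FitShallow}(Y,\rho,k)$ returns a tree of size
at most $\size(v)$.
\end{lemma}

\begin{proof}
We use induction on the height of the subtree at $v$. The claim is clear if $Y$
is pure. Otherwise, since $|Z|\le d$, Lemma~\ref{lem:anchor}(d) shows that $v$ is
not a leaf. So $k\ge1$, and $v$ queries some feature $i$.

If $i\in\Dom(\rho)$, then a child of $v$ anchors the same state by (b), and the
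induction hypothesis applies. If $i$ lies in a bucket $B$, then by (c) and
induction the candidate for $B$ exists and has size at most $\size(v_0)$.
Finally, suppose that $i$ is heavy. By (a) and (b), $(v_a,Z)$ anchors
$(Y_{i=a},\rho_{i\gets a})$ for both $a$. By induction, the candidate for $i$
exists and has size at most $\size(v_0)+\size(v_1)=\size(v)$.
\end{proof}

\subsection{Our learner for shallow trees}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Draw a sample $Y$ of $m=m(2^d)$ examples. For each one, compute
$C(x)=\textsc{Cert}_f(x)$ with $H=r=b=d$ and $\gamma=1/(400m)$. Return
$\textsc{FitShallow}(Y,\varnothing,d)$, with $c=d(2d+1)$ and $\tau=\eps/(4d)$.

Since $\bs(f,x)\le d$, no call to {\sc Cert} returns $\bot$. Since $T^\star$ has
at most $2^d$ leaves, all the sets $C(x)$ are $(d,d)$-certificates except with
probability $1/400$. In that case Lemma~\ref{lem:shallow-complete}, applied at
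the root, gives a tree of size at most $s$. By Lemma~\ref{lem:shallow-sound} it
has depth at most $d$ and makes at most $\eps m/2$ mistakes. By
Fact~\ref{fact:occam}, its error is at most $\eps$ except with a further
probability $1/400$.

All queries are made by {\sc Cert}. Here $Q=(2e)^d$, so there are
$2^{O(d)}\cdot\poly(1/\eps,\log n)$ of them. The recursion has depth $d$ and
branching factor at most $2L=O(d^3/\eps)$. Each call takes $O(n+Lcm)$ time apart
from its recursive calls. The total is $(d/\eps)^{O(d)}\cdot\tilde O(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
We use the reduction from testing to proper learning~\cite{GGR98}. Run the
learner with accuracy $\eps/2$, and reject if {\sc Cert} returns $\bot$ or the
search fails. Otherwise accept if and only if the hypothesis errs on at most a
$3\eps/4$ fraction of $O(1/\eps)$ fresh examples. The bounds on the running time
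and on the depth of the hypothesis hold for every $f$. So in the first case the
hypothesis has error at most $\eps/2$ with probability $0.99$, and in the second
any hypothesis has error more than $\eps$. A Chernoff bound separates the two.
\end{proof}

\section{Trees of unbounded depth: Proof of
Theorem~\ref{thm:size}}\label{sec:size}

\paragraph{Intuition.} A size-$s$ tree can have very long paths, but each path
enters the smaller of two subtrees at most $\log s$ times. We let the budget $k$
count only these steps. As in~\cite{EH89}, once one side of a split has been
solved with budget $k-1$, we commit to that split and solve the other side with
budget $k$. The split need not be the one that $T^\star$ makes. By
Lemma~\ref{lem:anchor}(a), committing to it does no harm.

\subsection{A helper algorithm with a budget of deviations}

The algorithm has an integer parameter $h$, the depth at which it cuts off.

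\begin{framed}
\noindent$\textsc{FitDeep}(Y,\rho,k)$:
\begin{enumerate}
\item If $Y$ is pure, return a leaf with its label. Otherwise, if $|\rho|=h$,
return a leaf labeled $0$.
\item If $k=0$, fail. Otherwise compute $\textsc{Shortlist}(Y,\Dom(\rho))$.
\item For each bucket $B$, try $\textsc{FitDeep}(Y_{-B},\rho,k-1)$. If one of
these trials succeeds, return its tree.
\item For each heavy $i$ and each $a\in\zo$, try
$\textsc{FitDeep}(Y_{i=a},\rho_{i\gets a},k-1)$. If none of these trials
succeeds, fail. Otherwise fix one successful pair $(i,a)$, with tree $T_a$.
\item Compute $T_{1-a}=\textsc{FitDeep}(Y_{i=1-a},\rho_{i\gets1-a},k)$, and fail
if this call fails. Return the tree that queries $i$ and has subtrees $T_0,T_1$.
\end{enumerate}
\end{framed}

\begin{lemma}[Success of {\sc FitDeep}]\label{lem:deep-complete}
Suppose that each $C(x)$ is an $(h+r,r)$-certificate. If $(v,Z)$ anchors
$(Y,\rho)$, and
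\[ |\rho|\le h,\qquad |Z|\le r-k,\qquad \size(v)<2^{k+1}, \]
then $\textsc{FitDeep}(Y,\rho,k)$ succeeds.
\end{lemma}

\begin{proof}
We use induction on $k+h-|\rho|$. We may assume that the call does not return in
Line~1, so $Y$ is not pure and $|\rho|<h$. By applying Lemma~\ref{lem:anchor}(b)
repeatedly, we may also assume that $v$ does not query a feature in
$\Dom(\rho)$. The depth of $v$ is at most $|\rho|+|Z|\le h+r$, so by (d) it is
not a leaf. Hence $\size(v)\ge2$, which forces $k\ge1$.

Let $v$ query $j$, and let $v_u$ be a child of minimum size, so that
$\size(v_u)<2^k$. If $j$ lies in a bucket $B$, then $(v_u,Z\cup\{j\})$ anchors
$(Y_{-B},\rho)$ by (c). If $j$ is heavy, then $(v_u,Z)$ anchors
$(Y_{j=u},\rho_{j\gets u})$ by (a) and (b). In both cases the hypotheses hold
with $k-1$ in place of $k$, so the corresponding trial succeeds by induction.

The call therefore returns in Line~3 or reaches Line~5 with some pair $(i,a)$.
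By (a), the state in Line~5 is anchored by the same $(v,Z)$. Its restriction is
one longer, so that call succeeds by induction too.
\end{proof}

We must also bound the mistakes caused by cutting off at depth $h$. Every split
uses up a feature in many certificates, so few examples can travel that far. Let
\[ W(Y,\rho)=\sum_{x\in Y}|C(x)\setminus\Dom(\rho)|. \]

\begin{lemma}[Accuracy of {\sc FitDeep}]\label{lem:deep-sound}
If $|\rho|\le h$ and $\textsc{FitDeep}(Y,\rho,k)$ returns $T$, then there is an
integer $0\le z\le|Y|$ such that $T$ misclassifies at most $2\tau k|Y|+z$
examples of $Y$, and
\[ \tau\,(h-|\rho|)\,z\le W(Y,\rho). \]
\end{lemma}

\begin{proof}
We use induction on the recursion. In Line~1, take $z=0$ if $Y$ is pure and
$z=|Y|$ otherwise. In Line~3, keep the value of $z$ from the successful trial.
At most $2\tau|Y|$ examples were discarded, and $W(Y_{-B},\rho)\le W(Y,\rho)$, so
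both claims hold.

In Line~5, let $z$ be the sum of the values for the two subtrees. The bound on
mistakes follows by adding. Adding the two displayed inequalities gives
\[ \tau\,(h-|\rho|-1)\,z\le W(Y,\rho)-w_Y(i). \]
Since $i$ is heavy, $\tau z\le\tau|Y|<w_Y(i)$. Adding this to the last
inequality completes the proof.
\end{proof}

\begin{lemma}[Complexity of {\sc FitDeep}]\label{lem:deep-time}
If $|\rho|\le h$, then $\textsc{FitDeep}(Y,\rho,k)$ makes at most $(3L(h+1))^k$
calls in all, and any tree it returns has size at most $(h-|\rho|+1)^k$.
\end{lemma}

\begin{proof}
Let $N(k)$ be the maximum number of calls, so $N(0)=1$. Following Line~5 gives a
chain of at most $h+1$ calls with budget $k$, each of which makes at most $2L$
trials. Hence
\[ N(k)\le(h+1)\big(1+2L\,N(k-1)\big)\le3L(h+1)\,N(k-1). \]
For the size, write $j=h-|\rho|$ and use induction. A leaf has size $1$, a tree
from Line~3 has size at most $(j+1)^{k-1}$, and a tree from Line~5 has size at
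most $j^{k-1}+j^k\le(j+1)^k$.
\end{proof}

\subsection{Our learner for trees of unbounded depth}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Set
\[ r=\lfloor\log s\rfloor,\qquad b=\Big\lceil\frac{12K}{\eps}\Big\rceil,\qquad
c=(2r+1)b,\qquad \tau=\frac{\eps}{12r},\qquad
h=\Big\lceil\frac{6c}{\tau\eps}\Big\rceil. \]
Draw $m=m((h+1)^r)$ examples and run {\sc Cert} on each, with $H=h+r$ and
$\gamma=1/(400m)$. Let $Y$ consist of the examples for which the output is not
$\bot$. Return $\textsc{FitDeep}(Y,\varnothing,r)$.

By Markov's inequality, $\Pr_{x\sim\mu}[\bs(f,x)>b]\le\eps/12$. By the Chernoff
bound, at most $\eps m/6$ examples are left out of $Y$, except with probability
$e^{-\eps m/36}<1/400$. Since $s<2^{r+1}$, every $x\in Y$ receives an
$(h+r,r)$-certificate, except with probability $1/400$. Assume that both of
these events occur, and also the event of Fact~\ref{fact:occam}. This has
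probability more than $0.99$.

Lemma~\ref{lem:deep-complete}, applied at the root, shows that we obtain a tree.
By Lemma~\ref{lem:deep-time} its size is at most $(h+1)^r$. Since
$W(Y,\varnothing)\le cm$, Lemma~\ref{lem:deep-sound} bounds its mistakes on the
whole sample by
\[ \frac{\eps m}{6}+2\tau rm+\frac{cm}{\tau h}\le\frac{\eps m}{2}. \]
Its error is therefore at most $\eps$.

The quantities $b,c,L,h,H$ are all polynomial in $Kr/\eps$. So $Q$, $m/\log n$,
and the number of calls to {\sc FitDeep} are all at most $(Kr/\eps)^{O(r)}$.
Each call takes $O(n+Lcm)$ time apart from its recursive calls, and
Lemma~\ref{lem:cert} bounds the rest of the work.
\end{proof}

\section{Building local certificates: Proof of
Lemma~\ref{lem:cert}}\label{sec:cert}

We collect disjoint sensitive blocks of size at most $t:=2r+1$ until no more can
be found. We use the following observation throughout:
\begin{equation}\label{eq:reach}
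x^{\oplus R}\text{ reaches the leaf }\lambda
\quad\Longleftrightarrow\quad R\cap\Dom(\pi_\lambda)=\Delta(x,\lambda).
\end{equation}

\subsection{Making a counterfactual sparse}

\begin{framed}
\noindent$\textsc{Shrink}(x,R)$:
\begin{enumerate}
\item If $R$ is not a sensitive block of $x$, fail.
\item While $|R|>t$: split $R$ into $t+1$ parts whose sizes differ by at most
one. If $R\setminus P$ is a sensitive block for some part $P$, replace $R$ by
$R\setminus P$. Otherwise fail.
\item Return $R$.
\end{enumerate}
\end{framed}

Each iteration that does not fail removes at least
$\lfloor|R|/(t+1)\rfloor\ge|R|/(2t+2)$ features. So {\sc Shrink} makes
$O(t^2\log n)$ queries. Any set it returns is a sensitive block of size at most
$t$ contained in the original $R$.

Call $R$ {\sl tame} if every leaf $\lambda$ with $\Delta(x,\lambda)\subseteq R$
has $|\Delta(x,\lambda)|\le t$.

\begin{lemma}\label{lem:shrink}
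If $R$ is a tame sensitive block, then $\textsc{Shrink}(x,R)$ succeeds.
\end{lemma}

\begin{proof}
Subsets of tame sets are tame, so it suffices to consider one iteration. Let
$\lambda$ be the leaf reached by $x^{\oplus R}$. By~\eqref{eq:reach} we have
$\Delta(x,\lambda)\subseteq R$, so $|\Delta(x,\lambda)|\le t$. One of the $t+1$
parts, say $P$, therefore misses $\Delta(x,\lambda)$. By~\eqref{eq:reach} again,
$x^{\oplus(R\setminus P)}$ also reaches $\lambda$, so $R\setminus P$ is a
sensitive block.
\end{proof}

\subsection{Finding a counterfactual that avoids a given set}

Let $p=r/(H+r)$, and note that $p\le1/2$.

\begin{lemma}\label{lem:draw}
Suppose that $T^\star$ has fewer than $2^{r+1}$ leaves and that $C$ is not an
$(H,r)$-certificate for $x$. Let $R$ contain each feature outside $C$
independently with probability $p$. Then $R$ is a tame sensitive block with
probability at least $1/(2Q)$.
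\end{lemma}

\begin{proof}
There is a leaf $\lambda$ of depth at most $H$, with label different from
$f(x)$, such that $\Delta:=\Delta(x,\lambda)$ has size at most $r$ and misses
$C$. Let $E$ be the event that $R\cap\Dom(\pi_\lambda)=\Delta$.
By~\eqref{eq:reach}, $R$ is a sensitive block whenever $E$ occurs. Moreover,
\[ \Pr[E]\ge p^r(1-p)^H=(1+H/r)^{-r}(1+r/H)^{-H}\ge1/Q. \]
Condition on $E$. The features outside $\Delta$ still enter $R$ independently,
each with probability $0$ or $p$. If a leaf $\lambda'$ has
$|\Delta(x,\lambda')|>t$, then $\Delta(x,\lambda')$ has at least $t+1-r=r+2$
elements outside $\Delta$. So it is contained in $R$ with probability at most
$2^{-(r+2)}$. By a union bound over the leaves, $R$ is tame with conditional
probability at least $1/2$.
\end{proof}

\subsection{Putting it all together}

The procedure $\textsc{Cert}_f(x)$ starts with $C=\varnothing$ and runs at most
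$b+1$ phases. In each phase it draws
\[ M=\big\lceil2Q\ln\big((b+1)/\gamma\big)\big\rceil \]
independent sets $R\subseteq[n]\setminus C$ as in Lemma~\ref{lem:draw}, and runs
{\sc Shrink} on each. If all of these runs fail, it returns $C$. Otherwise it
adds one of the returned blocks to $C$. If all $b+1$ phases add a block, it
returns $\bot$.

The number of queries is $O(bMt^2\log n)$. The added blocks are sensitive and
pairwise disjoint, so the output $\bot$ implies $\bs(f,x)>b$. Any other output
is a union of at most $b$ blocks, and so has size at most $tb$. This proves the
first property.

For the second, suppose that $C$ is not an $(H,r)$-certificate at the start of a
phase. By Lemmas~\ref{lem:shrink} and~\ref{lem:draw}, the probability that this
phase returns $C$ is at most $(1-1/(2Q))^M\le\gamma/(b+1)$. A union bound over
the phases completes the proof. \qed

\section{Trees over general feature spaces}\label{sec:real}

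Now let $f:X^n\to\zo$ be computed by a threshold tree $T^\star$ of depth at most
$d$ and size $s$. Two new issues arise. We cannot search all of $X^n$ for
counterfactuals, and a feature offers too many thresholds to try.

\paragraph{The reduction.} As in~\cite{BKLT22a}, we attach a Boolean function to
each example. That work moves features to their extreme values and relies on
monotonicity. For us any fixed reference point $o\in X^n$ will do, and we take
the first example. For $Z\subseteq[n]$, let $x^Z$ be $x$ with the features in
$Z$ replaced by those of $o$. Define $f_x:\zo^n\to\zo$ by
\[ f_x(y)=f\big(x^{\{i\,:\,y_i=1\}}\big). \]
Each test of $T^\star$ becomes a constant or a literal in $y$. So $f_x$ has a
Boolean decision tree of depth at most $d$, and a query to $f_x$ costs one query
to $f$. Let $C(x)=\textsc{Cert}_{f_x}(0^n)$, with $H=r=b=d$. This set has size
at most $c=d(2d+1)$, and except with probability $\gamma$,
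\begin{equation}\label{eq:hybrid}
f(x^Z)=f(x)\quad\text{for every $Z$ that is disjoint from $C(x)$.}
\end{equation}

\paragraph{Grids.} For $Y\ne\varnothing$ and a feature $i$, sort $Y$ by $x_i$
and let $g=\lfloor\tau|Y|\rfloor+1$. The {\sl grid} of $i$ is the set of values
at ranks $1,1+g,1+2g,\ldots$ and at rank $|Y|$. It has at most $1/\tau+2$
elements, including the smallest and largest values. At most $\tau|Y|$ examples
lie strictly between two consecutive grid values.

\paragraph{The search.} We replace the restriction by a set $A$ of features that
have already been read. These features remain available for further splits, and
are never put in a bucket.

\begin{framed}
\noindent$\textsc{FitThreshold}(Y,A,k)$:
\begin{enumerate}
\item If $Y$ is pure, return a leaf with its label. Otherwise, if $k=0$, fail.
\item Compute $\textsc{Shortlist}(Y,A)$, and let $I$ consist of $A$ and the heavy
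features. Form the following candidates, omitting any that involve a failed
call.
\begin{enumerate}
\item For each bucket $B$: the tree $\textsc{FitThreshold}(Y_{-B},A,k-1)$.
\item For each $i\in I$: the tree $\textsc{FitThreshold}(Y,A\cup\{i\},k-1)$.
\item For each $i\in I$ and consecutive values $\theta<\theta'$ in its grid: the
tree that tests $x_i\le\theta$ and whose subtrees for ``yes'' and ``no'' are
\begin{gather*}
\textsc{FitThreshold}(\{x\in Y:x_i\le\theta\},A\cup\{i\},k-1),\\
\textsc{FitThreshold}(\{x\in Y:x_i\ge\theta'\},A\cup\{i\},k-1).
\end{gather*}
\end{enumerate}
\item Return a candidate of minimum size, or fail if there is none.
\end{enumerate}
\end{framed}

In this section, $(v,Z)$ {\sl anchors} $(Y,A)$ if every feature tested strictly
above $v$ lies in $A\cup Z$, and for every $x\in Y$ the point $x^Z$ reaches $v$
and $C(x)\cap Z=\varnothing$.

\begin{lemma}[Success of {\sc FitThreshold}]\label{lem:threshold}
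Suppose that~\eqref{eq:hybrid} holds for every example. If $(v,Z)$ anchors
$(Y,A)$ and the subtree at $v$ has height at most $k$, then
$\textsc{FitThreshold}(Y,A,k)$ returns a tree of size at most $\size(v)$.
\end{lemma}

\begin{proof}
We use induction on the height of the subtree at $v$. If $v$ is a leaf, then
$f(x)=f(x^Z)$ is its label for every $x\in Y$, so $Y$ is pure. The claim is
clear for pure $Y$. We may thus assume that $Y$ is not pure, that $v$ makes a
test $x_i\le\theta^\star$, and that $k\ge1$.

If $i\in Z$, then all the points $x^Z$ proceed to the child $v'$ selected by
$o_i$. So $(v',Z)$ anchors $(Y,A)$, and the induction hypothesis applies.

Suppose that $i\notin Z$ and $i$ lies in a bucket $B$. Then $i\notin A\cup Z$, so
$i$ is not tested above $v$. Hence $x^{Z\cup\{i\}}$ still reaches $v$, and it
proceeds to the child $v'$ selected by $o_i$. So $(v',Z\cup\{i\})$ anchors
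$(Y_{-B},A)$. By induction, Line~2a gives a candidate of size at most
$\size(v')$.

In the remaining case $i\in I\setminus Z$, so the test at $v$ reads the true
value $x_i$. If it sends all of $Y$ to one child $v'$, then $(v',Z)$ anchors
$(Y,A\cup\{i\})$, and Line~2b gives a candidate of size at most $\size(v')$.
Otherwise there are consecutive grid values with
$\theta\le\theta^\star<\theta'$. The two children of $v$, each with the set $Z$,
anchor the two corresponding calls in Line~2c. By induction that candidate
exists and has size at most $\size(v)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:real}}

Draw a sample $Y$ of $m$ examples, where $m$ is chosen below, and compute the
sets $C(x)$ with $\gamma=1/(400m)$. Return
$\textsc{FitThreshold}(Y,\varnothing,d)$, with $\tau=\eps/(4d)$. Except with
probability $1/400$, Lemma~\ref{lem:threshold} applies at the root with
$Z=\varnothing$ and gives a tree of size at most $s$. Every candidate discards
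at most a $2\tau$ fraction of the current examples, and routes each of the
others to the subtree built for it. So the induction of
Lemma~\ref{lem:shallow-sound} shows that the tree has depth at most $d$ and
makes at most $\eps m/2$ mistakes.

Threshold tests split any $m'$ points in at most $n(m'+1)$ ways. Trees of depth
at most $d$ therefore label them in at most $(n(m'+1)+2)^{2^{d+1}}$ ways, and so
have VC dimension $V=O(2^d(d+\log n))$. By uniform convergence~\cite{VC71},
$m=O(V\log(1/\eps)/\eps^2)$ examples ensure that, except with probability
$1/400$, every such tree has error within $\eps/2$ of its error on the sample.
This proves correctness.

Since $|A|\le d$ throughout, each call makes $O((L+d)/\tau)=\poly(d/\eps)$
recursive calls, and the recursion has depth $d$. Each call takes
$O(n)+\poly(m,d/\eps)$ time apart from these. The bounds on time and queries now
follow as in Theorem~\ref{thm:depth}. \qed

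\section{Conclusion}

We have shown that, for inverse-polynomial accuracy in $d$, depth-$d$ decision
trees can be properly learned with queries in time $2^{O(d\log d)}\cdot\tilde
O(n)$ under every distribution. Our learners use queries only to obtain a
certificate for each example. They can thus be viewed as a way to assemble local
explanations of a model into a global one.

Three questions seem natural. Is the factor $\log d$ in the exponent necessary
for constant $\eps$? Can the dependence on $K$ in Theorem~\ref{thm:size} be
removed for monotone targets? Finally, does Theorem~\ref{thm:size} extend to
numerical features? Our reduction lets the reference point decide which subtree
to enter at a skipped node, whereas that theorem needs to enter the smaller one.

\end{document}
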